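\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\HH}{\mathrm H}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remarks}[Theorem]{Remarks}

\begin{document}

\title{The rigidity of smooth surfaces in $\PP^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

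In 1901 Severi \cite{Sev} proved that the projected Veronese surface is the only smooth surface in $\PP^4$ which is not linearly normal. With this exception an embedding in $\PP^4$ is therefore determined by its line bundle. On an irregular surface the line bundle has moduli of its own, and Severi's theorem does not say whether it can move together with its five sections. There are three known cases where it can, because an abelian variety acts on the surface: the quintic elliptic scrolls, the abelian surfaces of Horrocks and Mumford \cite{HM}, and Serrano's minimal bielliptic surfaces \cite{Ser}. The geometry which ties these three families together was worked out by Aure, Decker, Hulek, Popescu and Ranestad \cite{ADHPR}.

In this paper we prove that there is no other case, not even to first order (theorem \ref{T:main}). Combined with Severi's theorem this gives a statement without exceptions: \emph{every embedding of a smooth complex surface $S$ in $\PP^4$ is infinitesimally rigid up to automorphisms of $S$ and of $\PP^4$}, that is,
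\[
  \HH^0(T_{\PP^4}|_S)=\HH^0(T_{\PP^4})|_S+\HH^0(T_S)
\]
(theorem \ref{T:rigid}). In particular a surface of general type has only finitely many embeddings in $\PP^4$ up to projectivities.

A second consequence concerns the question which irregular surfaces lie in $\PP^4$. Up to pullback by finite maps, the list in \cite{ADHPR} consists of the three families above and of nonminimal abelian and bielliptic surfaces of degree 15. Further examples were found in \cite{ADS} and \cite{AR}. Naie and Reider \cite{NR} obtained classification results for surfaces on hypersurfaces of degree at most 5. We answer the question for nonspecial surfaces, with no assumption on the degree or on the equations: \emph{a smooth irregular surface in $\PP^4$ with $\HH^1(\cO_S(1))=0$ is a quintic elliptic scroll, or a minimal abelian or bielliptic surface of degree $10$} (corollary \ref{C:nonspecial}). This falls short of a classification of all irregular surfaces in $\PP^4$. For the remaining ones we only obtain the inequality $q\le 5h^1(\cO_S(1))$.

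The proof starts from the observation that the double point formula can be differentiated. If the embedding moves and the hyperplane class $H$ has velocity $\alpha\in\HH^1(\cO_S)$, then
\[
  \bigl((2d-20)H-5K\bigr)\cup\alpha=0,
\]
where $d$ is the degree and $K$ the canonical class. This settles the surfaces which are not of general type. For the others the Hodge index theorem turns it into a lower bound of order $d^2/10$ for the sectional genus. On the other hand $\alpha$ provides a general plane section of $S$ with two additional linear functions, and Castelnuovo's method then gives an upper bound of the same order. Most of the work consists in showing that the two bounds are incompatible.

The derivative takes its values in $\HH^2(\Omega^1_S)$, which is Bloch's formal tangent space to the Chow group of zero-cycles \cite{Bl} with differentials taken over $\CC$. Chern classes on infinitesimal thickenings have been used for projective questions in \cite{EGPS}. The play between the double point formula, the genus and $\chi(\cO_S)$ follows Ellingsrud and Peskine \cite{EP}, and the study of plane sections follows Eisenbud and Harris \cite{Ha}.

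\setcounter{section}{-1}
\section{Some facts about surfaces in $\PP^4$}

Throughout, $S\subset\PP^4$ is a smooth connected complex surface of degree $d$, sectional genus $\pi$ and irregularity $q$, and $\chi=\chi(\cO_S)$. We put $e=c_2(S)-K^2$. The formula of Noether and the double point formula read
\begin{equation}\label{e}
  e=12\chi-2K^2=5HK-d(d-10)=10(\pi-1)-d(d-5).
\end{equation}
Numerical equivalence is denoted by $\equiv$, ruled means birationally ruled, and $t_+=\max(t,0)$. We shall use the following known results.

\smallskip
\noindent(F1) If $S$ is not the projected Veronese surface, then every section of $\cO_S(1)$ is a linear form \cite{Sev}. In particular $h^0(\cO_S(1))=5$ if $q>0$.

\smallskip
\noindent(F2) If a general plane section of $S$ lies on a curve of degree $s$ and $d>s^2+1$, then $S$ lies on a hypersurface of degree $s$. This is the combination of the lifting theorems of Laudal and Gruson--Peskine \cite{GP} and of Roth \cite{Ro}.

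\smallskip
\noindent(F3) If $q>0$ and $S$ lies on a hypersurface of degree at most 3, then $S$ is a quintic elliptic scroll (\cite{Ro}, \cite{Ko}; see \cite[theorem 1.4]{NR}).

\smallskip
\noindent(F4) Let $S_0$ be a minimal irregular surface of general type with $K_{S_0}^2<4\chi$. Then its Albanese image is a curve \cite{Pa}, and the genus $\gamma$ of the Albanese fibres satisfies $K_{S_0}^2\ge(4-4/\gamma)\chi$ \cite{Xi}.

\smallskip
\noindent(F5) Let $S_0$ be a minimal elliptic surface over a curve of genus $b$, with fibre $F$. Then $K_{S_0}\equiv cF$ with $c\ge 2b-2+\chi$. If $\chi>0$, all holomorphic 1-forms come from the base. If $\chi=0$, the fibration becomes a product after a finite Galois base change and normalization (\cite[V.12]{BPV}, \cite[ch.\ VI]{Be}).

\section{The double point formula to first order}

The restricted Euler sequence gives an exact sequence
\begin{equation}\label{Euler}
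  \HH^0(\cO_S(1))^5\to\HH^0(T_{\PP^4}|_S)\xrightarrow{\ \partial\ }\HH^1(\cO_S)\to\HH^1(\cO_S(1))^5 .
\end{equation}
A section $\sigma$ of $T_{\PP^4}|_S$ is a first order deformation of the map $S\to\PP^4$. Up to sign, $\partial\sigma$ is the induced deformation of $\cO_S(1)$.

\begin{Definition}
A \emph{socle class} on $S$ is a nonzero $\alpha\in\HH^1(\cO_S)$ such that $x\alpha=0$ in $\HH^1(\cO_S(1))$ for every linear form $x$. Equivalently it is a nonzero element in the image of $\partial$.
\end{Definition}

We put
\[
  \Lambda=(2d-20)H-5K\in\HH^1(\Omega_S^1).
\]

\begin{Proposition}\label{P:derivative}
If $\alpha$ is a socle class, then $\Lambda\cup\alpha=0$ in $\HH^2(\Omega_S^1)$.
\end{Proposition}

\begin{proof}
A subscript $\varepsilon$ denotes the product with $\Spec\CC[\varepsilon]/(\varepsilon^2)$. By \eqref{Euler} there is a morphism $j\colon S_\varepsilon\to\PP^4_\varepsilon$ extending the given embedding, such that $j^*\cO(1)$ is the deformation of $\cO_S(1)$ with class $\alpha$. It is a regular closed embedding of codimension 2. Let $N$ be its normal bundle.

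The Atiyah class defines a Chern character from the Grothendieck ring $K^0(S_\varepsilon)$ of vector bundles to $\bigoplus\HH^i(\Omega^i_{S_\varepsilon/\CC})$, which is a ring homomorphism \cite[ch.\ V]{Il}. We compose it with the map induced by
\[
  \Omega^1_{S_\varepsilon/\CC}\to\Omega^1_{S_\varepsilon/\CC}\otimes\cO_S=\Omega^1_S\oplus\cO_S\,d\varepsilon .
\]
Then $j^*\cO(1)$ has first Chern class $\widetilde H=H+\alpha\,d\varepsilon$, while bundles pulled back from $S$ have their usual classes.

By the projective bundle theorem $K^0(\PP^4_\varepsilon)=\ZZ[t]/(1-t)^5$ with $t=[\cO(-1)]$. Restriction to $\PP^4$ shows that $[j_*\cO]$ equals $d(1-t)^2$ modulo $(1-t)^3$. Its derived pullback by $j$ is $1-[N^*]+[\det N^*]$, and $\ch_2$ of this class is $c_2(N)$. Hence $c_2(N)=d\,\widetilde H^2$. On the other hand $[N]=5[j^*\cO(1)]-1-[T_S]$, so
\[
  d\,\widetilde H^2=10\widetilde H^2+5\widetilde HK+K^2-c_2(S)
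\]
in $\HH^2(\Omega_S^2)\oplus\HH^2(\Omega_S^1)\,d\varepsilon$. The second component of this equation is the assertion.
\end{proof}

From now on, until theorem \ref{T:main}, we assume that $S$ has a socle class $\alpha$. Let $\omega$ be the holomorphic 1-form whose conjugate represents $\alpha$, and let $\varpi\in\HH^{1,1}(S,\mathbb R)$ be the class of $i\omega\wedge\bar\omega$. Then $\varpi^2=0$ and $H\varpi>0$. The class $\varpi$ is nonnegative on all curves and zero on rational curves. If $\omega$ comes from the base of a fibration, then $\varpi$ is a positive multiple of the class of a fibre.

If $S$ is not ruled, we denote by $K_0$ the pullback of the canonical class of its minimal model, and by $\nu$ the number of points blown up. Thus $K=K_0+E_1+\dots+E_\nu$, where the $E_i$ are the total transforms of the exceptional curves, and $e=12\chi-2K_0^2+2\nu$.

\begin{Corollary}\label{C:num}
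We have
\begin{gather}
  5K\varpi=(2d-20)H\varpi,\label{slope}\\
  \Lambda^2=25K^2-4(d-10)e=150\chi-\tfrac12(8d-55)e.\label{square}
\end{gather}
If $S$ is not ruled and $d\ge10$, then
\begin{gather}
  (8d-55)e\ge300\chi+2\nu(2d-15)^2,\label{key}\\
  (8d-55)K_0^2+4\nu(d-7)(d-10)\le48(d-10)\chi.\label{key2}
\end{gather}
\end{Corollary}

\begin{proof}
Multiplying $\Lambda\cup\alpha=0$ by $\omega$ gives $\Lambda\varpi=0$, which is \eqref{slope}. Formula \eqref{square} follows from \eqref{e}. The class $\Lambda+\sum(\Lambda E_i)E_i$ is orthogonal to the nonzero isotropic class $\varpi$. By the Hodge index theorem its square $\Lambda^2+\sum(\Lambda E_i)^2$ is at most $0$. Since $\Lambda E_i=(2d-20)HE_i+5\ge2d-15$, this gives \eqref{key}. Substituting for $e$ gives \eqref{key2}.
\end{proof}

\section{Surfaces of small degree or small Kodaira dimension}

\begin{Proposition}\label{P:small}
If $d\le10$, then $S$ is a quintic elliptic scroll, or a minimal abelian or bielliptic surface of degree $10$.
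\end{Proposition}

\begin{proof}
Let $d<10$. Then $K\varpi<0$ by \eqref{slope}, so $S$ is ruled over a curve of genus $q$. If $\delta$ is the degree of a fibre $F$, then \eqref{slope} says $\delta(10-d)=5$. Hence $(d,\delta)$ is $(5,1)$ or $(9,5)$. Write $S$ as a $\nu$-fold blow-up of a $\PP^1$-bundle, so that $K^2=8(1-q)-\nu$ and $e=4(q-1)+2\nu$.

In the first case $S$ is a scroll, so $\nu=0$ and $\pi=q$, and \eqref{e} gives $q=1$. In the second case $1\le HE_i\le4$, since $E_i$ is a proper part of a fibre. From $\Lambda F=0$ we get
\[
  \Lambda^2=-\sum(\Lambda E_i)^2=-\sum(5-2HE_i)^2\ge-9\nu .
\]
But $\Lambda^2=-184(q-1)-17\nu$ by \eqref{square}. Hence $q=1$, $\nu=0$ and $e=0$, whereas $e=10\pi-46$. So the second case does not occur.

Let $d=10$. Then $K\varpi=0$, so $S$ is not ruled, and $K_0^2=0$ by the Hodge index theorem. By \eqref{e}
\[
  12\chi+2\nu=5HK\ge5HK_0+5\nu .
\]
If $\chi>0$, then $S$ is elliptic over a curve of genus $q\ge1$, and (F5) gives $HK_0\ge3\chi$, a contradiction. Hence $\chi=\nu=HK=0$. So $S$ is an irregular surface with $K\equiv0$.
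\end{proof}

\begin{Proposition}\label{P:gentype}
If $d\ge11$, then $S$ is of general type. In particular $\chi>0$ and $e>0$.
\end{Proposition}

\begin{proof}
By \eqref{slope} we have $K\varpi>0$. This excludes ruled surfaces, Kodaira dimension 0 and, by (F5), elliptic surfaces with $\chi>0$. Suppose that $S$ has Kodaira dimension 1 and $\chi=0$. Then $\nu=0$ by \eqref{key2}, so $e=0$. By \eqref{e} the degree is a multiple of 5, hence $d\ge15$, and $5HK=d(d-10)$.

By (F5), $S$ is the quotient of a product $E\times B'$ by a finite group preserving the projection to $B'$, where $E$ is an elliptic curve. Since $K\varpi>0$, the invariant form $\omega$ is nonzero along $E$. So the group acts by translations in the direction of $E$, and the action of $E$ descends to $S$. Pulling back $\cO_S(1)$ by the orbit maps defines an equivariant morphism $S\to\Pic^\delta(E)$ for some $\delta>0$. Let $B$ be a connected component of a fibre and $G\subset E$ its stabilizer. Then $B$ is smooth, $S=(E\times B)/G$, and by the seesaw principle $\cO_S(1)$ pulls back to $A\boxtimes\cO_B(1)$ with $\deg A=\delta$.

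Let $\gamma$ and $\mu$ be the genus and the degree of $B$, and let $h=h^0(\cO_B(1))$. The direct image of $\cO_S(1)$ on $E/G$ pulls back to $A^{\oplus h}$, so it has no $\HH^1$. Therefore
\[
  5=h^0(\cO_S(1))=\frac{\delta h}{|G|},\qquad d=\frac{2\delta\mu}{|G|},\qquad HK=\frac{\delta(2\gamma-2)}{|G|}.
\]
It follows that $\mu=dh/10\ge3h/2$ and $\gamma=1+2\mu(\mu-h)/h$. In particular $h\ge3$. But Castelnuovo's bound for $B\subset\PP^{h-1}$ gives
\[
  \gamma\le\sum_{k\ge1}\bigl(\mu-1-k(h-2)\bigr)_+\le\frac{(\mu-h/2)^2}{2(h-2)}\le\frac{2\mu(\mu-h)}{3(h-2)}\le\frac{2\mu(\mu-h)}{h},
\]
a contradiction. So $S$ is of general type, and $e>0$ follows from \eqref{key}.
\end{proof}

\begin{Lemma}\label{L:pencil}
If $d\ge11$, then $d\ge15$. Moreover $e\ge30$ if $d=15$, $e\ge24$ if $d=16$, and $e\ge16$ if $d=17$ or $18$.
\end{Lemma}

\begin{proof}
Suppose that $K_0^2<4\chi$. By \eqref{key2} this is automatic for $d\le16$. By (F4) the Albanese map is a fibration over a curve. Let $F$ be a general fibre, of genus $\gamma$ and degree $\delta$. Then \eqref{slope} and (F4) give
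\begin{equation}\label{fibre}
  5(\gamma-1)=(d-10)\delta,\qquad\gamma\le\frac{4\chi}{4\chi-K_0^2}.
\end{equation}
For $d=11,12,13,14$ the inequality \eqref{key2} yields $\gamma\le(8d-55)/(65-4d)$, that is $\gamma\le1,2,3,6$. Since 5 divides $\delta$, the only solution is $d=14$, $\gamma=\delta=5$. There is no smooth curve with these invariants.

For the remaining assertions recall that \eqref{e} determines $e$ modulo 10.

Let $d=15$ and $e\in\{10,20\}$. Then $\chi\le4$ by \eqref{key}, and $K_0^2\le48\chi/13$. The case $(\chi,K_0^2)=(3,11)$ would require $e=20$ and $\nu=3$, contrary to \eqref{key}. In all other cases $\gamma\le8$. Since $\gamma=\delta+1$, Castelnuovo's bound shows that $F$ is a plane quintic. The planes of the fibres form a $\PP^2$-bundle over the base curve, which contains $S$ as a divisor. By adjunction $K-2H$ is numerically a multiple of $F$, so $\Lambda^2=0$. Now \eqref{square} implies that 13 divides $\chi$, a contradiction.

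Let $d=16$ and $e\le14$. Then $\chi\le3$, so $\gamma\le12$. By \eqref{fibre} we get $\delta=5$ and $\gamma=7$, which is impossible.

Let $d=17$ or $18$ and $e=6$. Then \eqref{key} gives $\chi=1$ and $\nu=0$, so $K_0^2=3$. Hence \eqref{fibre} applies and gives $d-9\le\gamma\le4$, which is absurd.
\end{proof}

\section{The plane sections}

In this section we assume $d\ge15$, and we shall arrive at a contradiction. By proposition \ref{P:gentype} the surface is of general type and $e>0$.

We first attach sections to $\alpha$. Represent it by a cocycle $(\alpha_{ij})$. For every linear form $x$ there are local sections $y_x^{(i)}$ of $\cO_S(1)$, depending linearly on $x$, with
\[
  y_x^{(j)}-y_x^{(i)}=\alpha_{ij}\,x .
\]
On the hyperplane section $C_x=S\cap\{x=0\}$ they glue to a section $y_x$ of $\cO_{C_x}(1)$. Its coboundary in $\HH^1(\cO_S)$ is $\alpha$. Hence \emph{$y_x$ is not the restriction of a linear form, for any $x\ne0$}. Moreover the expressions
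\[
  p(x\wedge x')=x\,y_{x'}-x'y_x
\]
are global sections of $\cO_S(2)$.

Let $x_0,x_1$ be general linear forms. We put $C=C_{x_0}$ and $Z=C\cap\{x_1=0\}$. Thus $Z$ consists of $d$ points in a plane $\Pi$. By (F2) and (F3), \emph{$Z$ lies on no cubic curve}. On $Z$ we have the sections $y_0=y_{x_0}$ and $y_1=y_{x_1}$. We define
\begin{align*}
  A_k&=\text{image of }\HH^0(\cO_S(k))\to\HH^0(\cO_Z(k)),& a_k&=\dim A_k,\\
  M_k&=\text{image of }\HH^0(\cO_C(k))\to\HH^0(\cO_Z(k)),& m_k&=\dim M_k,
\end{align*}
as well as $X=A_1$ and $Y=X+\langle y_0,y_1\rangle$. By (F1), $X$ is the space of linear forms on $\Pi$. The sections $p(x\wedge x_0)$ and $p(x\wedge x_1)$ show that
\[
  XY\subset A_2,\qquad\text{and we have}\qquad X+\langle y_0\rangle\subset M_1 .
\]
Furthermore $\dim Y=5$. Indeed, suppose that $y_x$ agrees on $Z$ with a linear form $\ell$, for some nonzero $x\in\langle x_0,x_1\rangle$. Since $h^0(\cO_{C_x})=1$, the section $y_x-\ell$ is then a constant multiple of an equation of $Z$ in $C_x$. So $y_x$ would be a linear form.

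Let $B_k\subset\HH^0(\cO_C(k))$ be the image of $\HH^0(\cO_S(k))$, and let $b_k=\dim B_k-\dim B_{k-1}$. Riemann--Roch on $C$ and on $S$ in large degree gives
\begin{equation}\label{RR}
  \pi=\sum_{k\ge1}(d-m_k)=\sum_{k\ge1}(d-b_k),\qquad\chi=1+\sum_{k\ge2}(k-1)(d-b_k).
\end{equation}
The kernel of $B_k\to A_k$ contains $x_1B_{k-1}$. For $k=2$ it also contains $x_1y_0$, which is not in $x_1B_1$. Hence
\begin{equation}\label{b}
  b_1=3,\qquad b_2\ge a_2+1,\qquad b_k\ge a_k .
\end{equation}

As $(x_0,x_1)$ varies, the monodromy group of $Z$ is the full symmetric group \cite{Ha}. We call a subspace $U\subset\HH^0(\cO_Z(k))$ \emph{natural} if it depends rationally on $(x_0,x_1)$. The spaces $A_k$, $M_k$, $Y$, $X+\langle y_0\rangle$ and their products are natural. By the uniform position principle any $\dim U$ points of $Z$ impose independent conditions on a natural space $U$. The next lemma is a form of Castelnuovo's lemma (cf.\ \cite{Ha}, \cite{Ci}).

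\begin{Lemma}\label{L:product}
Let $U$ and $U'$ be natural spaces of dimensions $u,u'\ge2$.

\noindent{\rm(i)} $\dim UU'\ge\min(d,u+u'-1)$.

\noindent{\rm(ii)} $\dim XU\ge\min(d-1,u+3)$ and $\dim M_1U\ge\min(d-1,u+4)$.
\end{Lemma}

\begin{proof}
(i) Among $\min(d,u+u'-1)$ points of $Z$, any one is separated from the others by the product of an element of $U$ and an element of $U'$.

(ii) Let $U'$ be $X$ or $X+\langle y_0\rangle$. In view of (i) we have to exclude that $\dim UU'=u+u'-1\le d-2$. Suppose that this holds. Choose $u-2$ points of $Z$, and let $\langle f,g\rangle\subset U$ be the pencil vanishing there. It has no other base points. The subspace of $UU'$ vanishing at these points has dimension $u'+1$ and contains $U'f+U'g$. So there are $u'-1$ independent relations $l_if=l_i'g$ with $l_i,l_i'\in U'$.

A product of nonzero elements of $U$ and $U'$ has at most $u+u'-2<d$ zeros, so it is nonzero. Hence in any nontrivial relation $lf=l'g$ the elements $l,l'$ are independent. This means that the matrix with columns $(l_i,l_i')$ is 1-generic. Its minors define a rational normal curve in $\PP^{u'-1}$ through the other $d-u+2\ge u'+3$ points. Such a curve is determined by $u'+2$ of its points. Exchanging the chosen points one at a time, we see that it contains all of $Z$. Then $Z\subset\Pi$ lies on a curve of degree at most 3, a contradiction.
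\end{proof}

\begin{Lemma}\label{L:relations}
We have $\dim XY\ge9$. If equality holds, then we are in one of the following two cases.

\noindent{\rm(a)} $Z$ lies on an integral quartic $\Delta\subset\Pi$, and there is a torsion free sheaf $\cC\supset\cO_\Delta$ of rank one, equal to $\cO_\Delta$ near $Z$, with a resolution
\[
  0\to\cO_\Pi(-2)^3\to\cO_\Pi(-1)^2\oplus\cO_\Pi\to\cC\to0 .
\]
Its three generators restrict to $y_0,y_1,1$ on $Z$.

\noindent{\rm(b)} There is a nonzero $\ell\in X$ such that $\ell Y$ is the space of conics through a point of $\Pi$.
\end{Lemma}

\begin{proof}
The space $XY$ is spanned by 12 monomials. Assume $\dim XY\le9$, and choose three independent relations, rationally in $(x_0,x_1)$. We write them as
\[
  \mathbf a\,y_0+\mathbf b\,y_1+\mathbf Q=0\quad\text{on }Z,
\]
where $\mathbf a,\mathbf b$ are columns of three linear forms and $\mathbf Q$ is a column of three conics. The rows of $(\mathbf a\ \mathbf b)$ are independent over $\CC$, since $Z$ lies on no conic.

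The matrix $(\mathbf a\ \mathbf b)$ has generic rank 2. Otherwise it would be of the form $\mathbf c\cdot(t_0,t_1)$, where $t_0,t_1\in\CC$ and the entries of $\mathbf c$ are a basis of $X$. The cubics $\mathbf c\times\mathbf Q$ would vanish on $Z$, hence identically. Then $\mathbf Q=\lambda\mathbf c$ and $t_0y_0+t_1y_1=-\lambda\in X$, contrary to $\dim Y=5$. The minors of $(\mathbf a\ \mathbf b)$ are conics, so they do not all vanish on $Z$. By monodromy the rank is 2 at every point of $Z$.

Suppose that $\det(\mathbf a\ \mathbf b\ \mathbf Q)\ne0$. This determinant defines a quartic $\Delta$ through $Z$. A line, a conic and a cubic contain at most 2, 5 and 9 points of $Z$, so $\Delta$ is integral. The three relations define the sheaf $\cC$ of (a). For $k\ge1$ we have $h^0(\cC(k))=\chi(\cC(k))=4k+1$, so a nonzero section of $\cC(k)$ has a cokernel of length $4k+3$. Hence
\begin{equation}\label{4k}
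  \dim X^{k-1}Y=4k+1\qquad\text{if }4k+3<d .
\end{equation}
In particular $\dim XY=9$.

Now suppose that the determinant vanishes. Let $\mathbf c$ be $\mathbf a\times\mathbf b$ divided by the greatest common divisor of its entries. Then $\mathbf a,\mathbf b,\mathbf Q$ are syzygies of $\mathbf c$, and $\mathbf c$ has degree 1 or 2. If the degree is 2, then $\mathbf Q=\lambda_0\mathbf a+\lambda_1\mathbf b$ by the Hilbert--Burch theorem. This gives $y_0=-\lambda_0$ on $Z$, which is impossible. If $\mathbf c$ is linear with dependent entries, we may assume $\mathbf c=(c_1,c_2,0)$. Then the first two relations are $c_2\rho$ and $-c_1\rho$ for a nonzero $\rho\in Y$. So $\rho$ vanishes at $d-1$ points of $Z$, which is again impossible.

Hence the entries of $\mathbf c$ are a basis of $X$. By the Koszul complex $\mathbf a=\mathbf c\times\mathbf v_0$, $\mathbf b=\mathbf c\times\mathbf v_1$ and $\mathbf Q=\mathbf c\times\mathbf L$, with independent constant vectors $\mathbf v_0,\mathbf v_1$ and a vector $\mathbf L$ of linear forms. The relations say that $y_0\mathbf v_0+y_1\mathbf v_1+\mathbf L$ is proportional to $\mathbf c$ at each point of $Z$. Complete $\mathbf v_0,\mathbf v_1$ to a basis, and let $(\ell_0,\ell_1,\ell)$ and $(\lambda_0,\lambda_1,\lambda)$ be the coordinates of $\mathbf c$ and $\mathbf L$. Then $\ell(y_i+\lambda_i)=\lambda\ell_i$ on $Z$ for $i=0,1$. Here $\lambda$ is not a multiple of $\ell$, since $y_0\notin X$. Thus $\ell Y=\ell X+\lambda X$, which is (b). As $Z$ lies on no cubic, $\dim XY\ge\dim\ell XY=9$.
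\end{proof}

\begin{Proposition}\label{P:18}
We have $d\ge18$.
\end{Proposition}

\begin{proof}
Let $15\le d\le17$. By lemmas \ref{L:product} and \ref{L:relations} we have $a_2\ge9$, $a_3\ge12$ and $a_4=d$. If $d=17$, then even $a_3\ge13$. For $\dim XY\ge10$ this follows from lemma \ref{L:product}, and in case (a) from \eqref{4k}. In case (b) the space $\ell X^2Y$ is the image of the 14-dimensional space of quartics through a point. At most one quartic curve contains $Z$, because every such curve is integral.

Hence $b_k\ge\beta_k$, where $\beta_1=3$, $\beta_2=10$, $\beta_k=d$ for $k\ge4$, and $\beta_3=12,12,13$ for $d=15,16,17$. Put $T=\sum(b_k-\beta_k)$. By \eqref{e} and \eqref{RR} we have $e=e_0-10T$, and
\[
  \chi\ge\chi_0-3T-\sum_{j\ge4}\tau_j,\qquad\tau_j=\sum_{k>j}(b_k-d),
\]
where $(e_0,\chi_0)=(40,12),(44,15),(36,16)$ for $d=15,16,17$.

Since $m_k=d$ for $k\ge4$, the number $\tau_j$ is the codimension of $B_j$ in $\HH^0(\cO_C(j))$. Let $\cF$ be the kernel of the surjection $B_4\otimes\cO_{\PP^3}(-4)\to\cO_C$. Then $\tau_j\le h^1(\cF(j))$ for $j\ge4$, and $h^1(\cF(4))=\tau_4\le T$. The restriction of $\cF$ to $\Pi$ is 5-regular, because $a_4=d$. By Mumford's argument \cite[lecture 14]{Mu} the sequence $h^1(\cF(j))$, $j\ge4$, decreases strictly until it reaches zero. Therefore
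\[
  \chi\ge\chi_0-3T-T(T+1)/2 .
\]
We compare this with \eqref{key} for the values of $e$ allowed by lemma \ref{L:pencil}:
\[
\begin{array}{c|cc|ccc|ccc}
  d&15&15&16&16&16&17&17&17\\
  e&40&30&44&34&24&36&26&16\\ \hline
  \chi\ge&12&8&15&11&6&16&12&7\\
  \chi\le&8&6&10&8&5&9&7&4
\end{array}
\]
Each column is a contradiction.
\end{proof}

The next two lemmas exclude configurations of $Z$ for geometric reasons. For surfaces fibred in plane curves, which appear in the first proof, compare \cite{Ra}.

\begin{Lemma}\label{L:quartic}
$Z$ lies on no integral quartic of geometric genus $g\le1$.
\end{Lemma}

\begin{proof}
Suppose that $\Delta$ is such a quartic. Since $d\ge18$, (F2) gives a quartic hypersurface $W\supset S$, and $W\cap\Pi=\Delta$ by B\'ezout's theorem. By (F3), $S$ is not contained in the singular locus of $W$. Let $\widetilde W\to W$ be a resolution which is an isomorphism over the smooth locus, and let $L$ be the pullback of $\cO(1)$. The preimage of a general hyperplane is a smooth surface $\widetilde W_1$, and the preimage $\widetilde\Delta$ of $\Pi$ is the normalization of $\Delta$. By Kawamata--Viehweg vanishing
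\[
  \HH^1(\cO_{\widetilde W})\cong\HH^1(\cO_{\widetilde W_1})\hookrightarrow\HH^1(\cO_{\widetilde\Delta}).
\]

If $\widetilde W$ is regular, then $h^0(L)=2+h^0(L|_{\widetilde\Delta})=7-g\ge6$. No nonzero section of $L$ vanishes on the strict transform of $S$, since $d>L^3=4$. So $h^0(\cO_S(1))\ge6$, contrary to (F1).

Otherwise $g=1$, and the Albanese variety of $\widetilde W$ is an elliptic curve $E$. The map $\widetilde\Delta\to E$ is an isogeny. By Bertini's theorem the preimage of $\widetilde\Delta$ in any connected \'etale cover of $\widetilde W$ is connected, so this isogeny is an isomorphism. The general fibre of $\widetilde W\to E$ is therefore mapped onto a plane. So the image of $\widetilde W$ in $E\times\PP^4$ is a $\PP^2$-bundle $P=\PP(\cE)$, birational to $W$, where $\cE$ is a quotient of $\cO_E^5$ of rank 3 and degree 4. The rational map from $S$ to $E$ is a morphism, so $S$ is embedded in $P$. We write $S\equiv\delta H-mF$ with $F$ a fibre of $P$. Then $d=4\delta-m$.

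Since $h^0(\cE)\ge5>\deg\cE$, there is a nonzero map $\cE\to\cO_E$. It is surjective because $\cE$ is globally generated. The corresponding section of $P$ is contracted in $\PP^4$, so it does not lie on $S$. Intersecting it with $S$ gives $m\le0$, that is $d\ge4\delta$. On the other hand the normal bundle of $S$ in $\PP^4$ has total Chern class
\[
  (1+\delta H-mF)\bigl((1+H)^2+4F(1+H)\bigr),
\]
and the self-intersection formula becomes $d(4\delta+1-d)=4\delta(\delta-1)$. The only solutions with $d\ge4\delta>0$ are $(d,\delta)=(5,1)$ and $(8,2)$, a contradiction.
\end{proof}

\begin{Lemma}\label{L:caseb}
If $m_1=4$, then case {\rm(b)} of lemma \ref{L:relations} does not occur.
\end{Lemma}

\begin{proof}
For a nonzero linear form $\ell$ on $\PP^4$ let $R_\ell$ be the space of linear forms $x$ such that $p(\ell\wedge x)$ is the restriction of a quadric. It contains $\ell$. For $x\in R_\ell$ the section $xy_\ell$ of $\cO_{C_\ell}(2)$ is a quadric.

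We first show that $\dim R_\ell\le3$ for every $\ell$. Otherwise $y_\ell\,\mathbf x=\mathbf Q$ on $C_\ell\subset\PP^3$, where $\mathbf x$ is a vector of three independent linear forms on $\PP^3$ and $\mathbf Q$ is a vector of quadrics. The cubics $\mathbf x\times\mathbf Q$ vanish on $C_\ell$. They are not all zero, since otherwise $\mathbf Q=\lambda\mathbf x$, and then $y_\ell=\lambda$ because $C_\ell$ has no embedded points. Let $f$ be their greatest common divisor. By the Koszul complex $\mathbf x\times\mathbf Q=f\cdot(\mathbf x\times\mathbf L)$ and $\mathbf Q=f\mathbf L+\lambda\mathbf x$ for some $\mathbf L$ and $\lambda$. In particular $\deg f\le2$.

If $\deg f=0$, then $d\le9$.

If $\deg f=1$, the entries of $\mathbf x\times\mathbf L$ are quadrics without common factor. They are independent, since two coprime quadrics have no linear syzygy. So a curve on which they vanish has degree at most 3. They vanish on $C_\ell-D$, where $D$ is the fixed part of the pencil cut on $S$ by the hyperplanes through the plane $\ell=f=0$. Thus $S$ is covered by curves of degree at most 3, which is impossible for a surface of general type.

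If $\deg f=2$, then $\mathbf L$ is constant. So the nonzero section $y_\ell-\lambda$ is annihilated by the ideal of a line $\Gamma$. Then $\Gamma\subset C_\ell$, and $y_\ell-\lambda$ is a section of $\cO_\Gamma(H-(C_\ell-\Gamma))=\cO_\Gamma(\Gamma)$. Hence $\Gamma^2\ge0$, which is again impossible.

Next, $\dim R_\ell\le2$ for general $\ell$. Indeed, let $x'y_\ell=Q'$ and $x''y_\ell=Q''$ with $x',x''$ independent on $\PP^3$. The cubic $x'Q''-x''Q'$ contains the general hyperplane section $C_\ell$, so it is zero. Then $Q'=\lambda x'$ and $y_\ell=\lambda$, a contradiction.

Now assume (b) and $m_1=4$. Then $\HH^0(\cO_C(1))$ is spanned by $y_0$ and the linear forms. Using (F1) we see that every section of $\cO_S(2)$ vanishing on $Z$ is the sum of a quadric and a multiple of $p(x_0\wedge x_1)$. Lift the form $\ell$ of (b) to $\PP^4$. The sections $p(\ell\wedge x_0)$ and $p(\ell\wedge x_1)$ agree on $Z$ with quadrics. After adding to $\ell$ a suitable combination of $x_0$ and $x_1$, they are therefore quadrics on $S$. Hence a general pencil $\langle x_0,x_1\rangle$ lies in some $R_\ell$ of dimension 3. But such $\ell$ depend on at most 3 parameters, and each of these $R_\ell$ contains a 2-dimensional family of pencils. This is a contradiction, since the pencils depend on 6 parameters.
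\end{proof}

We now compare the two bounds for the genus. Let $n$ be the least integer with $5n\ge d$. Note that $n\ge4$.

\begin{Lemma}\label{L:growth}
{\rm(i)} If $m_k\ge5k$ for $2\le k<n$, then equality holds for all these $k$, and $m_1=4$.

\noindent{\rm(ii)} It is impossible that $a_k\ge5k$ for all $k$ with $2\le k<n$.

\noindent{\rm(iii)} We have $m_2\le10$. If $m_2=10$, then $m_3\le15$.
\end{Lemma}

\begin{proof}
Put $s_1=4$, $s_k=5k$ for $2\le k<n$, $s_n=\min(d,5n-1)$ and $s_k=d$ for $k>n$. Let $r\in\{0,\dots,4\}$ be the residue of $d$ modulo 5. By \eqref{e} and \eqref{RR}
\[
  e=\rho-10\sum_{k\ge1}(m_k-s_k)=\rho-10\sum_{k\ge1}(b_k-s_k),
\]
where $\rho=r(5-r)$ if $r\ne0$, and $\rho=10$ if $r=0$. Since $e>0$ and $\rho\le10$, both sums are at most $0$.

(i) Lemma \ref{L:product} (i), applied to $M_2M_{n-2}$ and then to multiplication by $X$, gives $m_k\ge s_k$ for $k\ge n$. So $m_k\ge s_k$ for all $k$, and equality must hold.

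(ii) In the same way $b_k\ge a_k\ge s_k$ for $k\ge3$. Moreover $b_1=s_1-1$ and $b_2\ge s_2+1$ by \eqref{b}. Again equality holds throughout, and \eqref{RR} gives
\[
  \chi\ge1+(d-11)+2(d-15)=3d-40 .
\]
Since $e\le10$, this contradicts \eqref{key}.

(iii) We use lemma \ref{L:product}. If $m_2\ge11$, then $m_3\ge15$ and $m_{k+2}\ge\min(d,m_k+10)$. If $m_2=10$ and $m_3\ge16$, then $m_4\ge\min(d-1,20)$ and $m_{k+3}\ge\min(d,m_k+15)$. Both contradict (i).
\end{proof}

\begin{Lemma}\label{L:five}
Let $U\subset\HH^0(\cO_Z(1))$ be a natural space of dimension $5$ containing $X$, with $\dim U^2\le10$. Then $\dim U^k\ge5k$ for $1\le k<n$.
\end{Lemma}

\begin{proof}
The space $U$ embeds $Z$ in a $\PP^4$, where it lies on at least five independent quadrics. The base locus of the quadrics through $Z$ has at most 16 irreducible components \cite[12.3]{Fu}. The subsets which they cut on $Z$ are permuted by the monodromy. A nonempty proper subset has at least $d>16$ translates, so some component $\Gamma$ contains $Z$.

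A nondegenerate integral surface in $\PP^4$ lies on at most three independent quadrics, so $\Gamma$ is a curve. Its Hilbert function satisfies $h_\Gamma(1)=5$ and
\[
  h_\Gamma(k)-h_\Gamma(k-1)\ge\min(\deg\Gamma,3k+1).
\]
Since $h_\Gamma(2)\le10$, the degree is 4 or 5. In the first case $\Gamma$ would project to a rational quartic through $Z$ in $\Pi$, contrary to lemma \ref{L:quartic}. So $\deg\Gamma=5$ and $h_\Gamma(k)\ge5k$. For $5k<d$ every form of degree $k$ vanishing on $Z$ vanishes on $\Gamma$, and hence $\dim U^k=h_\Gamma(k)$.
\end{proof}

We can now drop the standing assumptions and prove the classification.

\begin{Theorem}\label{T:main}
A smooth surface $S\subset\PP^4$ has a socle class if and only if it is a quintic elliptic scroll, or a minimal abelian or bielliptic surface of degree $10$. In these cases $\partial$ maps $\HH^0(T_S)$ onto $\HH^1(\cO_S)$.
\end{Theorem}

\begin{proof}
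On each of the listed surfaces an abelian variety $A$ of dimension $q$ acts with finite kernel. (The scroll is the symmetric square of an elliptic curve, see \cite{ADHPR}.) Consider the homomorphism $A\to\Pic^0(S)$, $a\mapsto a^*H-H$. The identity component of its kernel acts on $S$ through $\PGL_5$, hence trivially. So this homomorphism is an isogeny. Up to sign its differential is the restriction of $\partial$ to the Lie algebra of $A$. This proves the last assertion and the existence of a socle class.

Conversely let $S$ have a socle class. By proposition \ref{P:small}, lemma \ref{L:pencil} and proposition \ref{P:18} we have to exclude $d\ge18$. By lemma \ref{L:growth} (iii) we have $m_2\le10$.

We claim that $m_1=4$. Since $m_2\ge\min(d,2m_1-1)$, the only other possibility is $m_1=5$. Then lemma \ref{L:five} applies to $U=M_1$, and its conclusion contradicts lemma \ref{L:growth} (i).

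Next we claim that $\dim XY=9$. Otherwise $XY=M_2$ has dimension 10, so $y_0^2\in XY$. The same holds with $x_0$ replaced by a general member of the pencil $\langle x_0,x_1\rangle$. Hence $Y^2=XY$, and $Y^k=X^{k-1}Y\subset A_k$ for all $k\ge2$. Now lemma \ref{L:five}, applied to $U=Y$, contradicts lemma \ref{L:growth} (ii).

By lemma \ref{L:caseb} we are in case (a) of lemma \ref{L:relations}. By lemma \ref{L:quartic} the quartic $\Delta$ is smooth or has a single node or ordinary cusp. If $\cC$ is invertible, put $\Gamma=\Delta$. If not, let $\Gamma$ be the normalization of $\Delta$; then $\cC$ is the direct image of a line bundle on $\Gamma$. In both cases $\cC(1)$ corresponds to a line bundle
\[
  L=\cO_\Gamma(1)(D),\qquad\deg D=g,
\]
where $g\in\{3,2\}$ is the arithmetic genus of $\Gamma$, and $D$ is an effective Cartier divisor disjoint from $Z$. The space $\HH^0(L(k-1))$ has dimension $4k+1$ and restricts to $X^{k-1}Y$ on $Z$. The bundle $L$ is generated by $y_0$, $y_1$ and the linear forms, and the latter vanish on $D$. As $x_0$ is general in its pencil, $y_0$ generates $L$ along $D$.

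It follows that $\HH^0(L(1))+\langle y_0^2\rangle$ is a 10-dimensional space of sections of $L^2$. Since $\deg L^2\le14<d$, it injects into $M_2$. So $m_2=10$.

Since $\HH^1(\cO_\Gamma(2))=0$, the map $\HH^0(L(1))\to\HH^0(L(1)|_D)$ is surjective. Therefore
\[
  \HH^0(L(2))+y_0\HH^0(L(1))\subset\HH^0(L^2(1))
\]
has dimension at least $13+g$. If $g=2$ we add the section $y_0^3$ and pass to $L^3$. In both cases we obtain 16 independent sections of a line bundle of degree 18 on $\Gamma$ whose restrictions to $Z$ lie in $M_3$. If $d\ge19$, this gives $m_3\ge16$, contrary to lemma \ref{L:growth} (iii). If $d=18$, it gives $m_3\ge15$, and $m_4=18$ by lemma \ref{L:product} (i). Then $\pi\le14+8+3=25$, so $e\le6$. This contradicts lemma \ref{L:pencil}.
\end{proof}

\section{Rigidity and nonspecial surfaces}

\begin{Theorem}\label{T:rigid}
Let $S\subset\PP^4$ be a smooth surface.

\noindent{\rm(i)} $\HH^0(T_{\PP^4}|_S)=\HH^0(T_{\PP^4})|_S+\HH^0(T_S)$.

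\noindent{\rm(ii)} The kernel of the Kodaira--Spencer map $\HH^0(N_S)\to\HH^1(T_S)$ consists of the deformations induced by $\PGL_5$.

\noindent{\rm(iii)} The scheme of closed embeddings of $S$ in $\PP^4$ is smooth, and its connected components are the orbits of $\PGL_5\times\Aut^0(S)$.
\end{Theorem}

\begin{proof}
(i) If $S$ is not the projected Veronese surface, then the kernel of $\partial$ is $\HH^0(T_{\PP^4})|_S$ by (F1) and \eqref{Euler}. By theorem \ref{T:main} the image of $\partial$ is $\partial\HH^0(T_S)$. For the Veronese surface note that the centre of an isomorphic projection from $\PP^5$ corresponds to a smooth conic. Hence the embeddings of $\PP^2$ in $\PP^4$ by conics form a single orbit of $\PGL_5\times\PGL_3$. They also form an open subset of the projective space of 5-tuples of conics, whose tangent space is $\HH^0(T_{\PP^4}|_S)$. So the differential of the orbit map is surjective.

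(ii) This follows from (i) and the normal sequence.

(iii) The tangent space to the scheme of embeddings is $\HH^0(T_{\PP^4}|_S)$. By (i) it is the tangent space of the orbit at every point. So the scheme is smooth and all orbits are open.
\end{proof}

\begin{Corollary}\label{C:finite}
Up to projectivities and automorphisms, a smooth projective surface has only finitely many embeddings in $\PP^4$ with hyperplane section in a given numerical class. A surface of general type has only finitely many embeddings in $\PP^4$ up to projectivities.
\end{Corollary}

\begin{proof}
The embeddings with given numerical class form a scheme of finite type, so the first assertion follows from theorem \ref{T:rigid} (iii). The degree of a smooth surface in $\PP^4$ is bounded in terms of $K^2$ and $\chi$ (\cite{EP}; see \cite[theorem 1.1 and proposition 1.2]{NR}). So for a fixed surface of general type $H^2$ is bounded, and by \eqref{e} so is $HK_0\le HK$. Since $K_0^2>0$, the Hodge index theorem leaves finitely many numerical classes $H$. Finally $\Aut^0(S)$ is trivial.
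\end{proof}

\begin{Corollary}\label{C:nonspecial}
The smooth irregular surfaces in $\PP^4$ with $\HH^1(\cO_S(1))=0$ are exactly the quintic elliptic scrolls and the minimal abelian and bielliptic surfaces of degree $10$. All other smooth surfaces in $\PP^4$ satisfy $q\le5h^1(\cO_S(1))$.
\end{Corollary}

\begin{proof}
On the listed surfaces $H-K$ is ample, so they are nonspecial by Kodaira vanishing. On all others the map $\HH^1(\cO_S)\to\HH^1(\cO_S(1))^5$ is injective by theorem \ref{T:main}.
\end{proof}

\begin{Corollary}
Let $S\subset\PP^4$ be a smooth surface with $q\le1$. Its general hyperplane section is linearly normal, unless $S$ is a projected Veronese surface, a quintic elliptic scroll or a minimal bielliptic surface.
\end{Corollary}

\begin{proof}
If $S$ is linearly normal, then $C_x$ is linearly normal if and only if multiplication by $x$ is injective on $\HH^1(\cO_S)$. If $q=1$ and this fails for general $x$, then $S$ has a socle class.
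\end{proof}

\begin{Remarks}
(i) The hypothesis of corollary \ref{C:nonspecial} cannot be weakened to $h^1(\cO_S(1))\le1$. By Riemann--Roch the elliptic conic bundles of degree 8 in \cite{ADS} have $h^1(\cO_S(1))=1$. The surfaces of degree 15 in \cite{ADHPR} have $h^1(\cO_S(1))=10$.

(ii) Theorem \ref{T:rigid} is special to $\PP^4$. Every smooth projective surface has embeddings in $\PP^5$ which are not rigid, since one can vary the centre of a general projection from a projective space of large dimension.
\end{Remarks}

\end{document}
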